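\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,array,booktabs}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\ee}{\mathbf{e}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pic}{Pic}
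\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[The moduli space of K3 surfaces of genus 41]{On the Kodaira dimension and a minimal model of the moduli space of K3 surfaces of genus 41}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study pluricanonical forms on the moduli space of polarized K3 surfaces of degree $80$, that is, of genus $41$.
We prove that every plurigenus of this $19$-dimensional variety equals one, so that its Kodaira dimension is zero.
It appears to be the first moduli space of polarized K3 surfaces shown to be neither uniruled nor of general type.
The proof combines a lower bound for the weight of weak Jacobi forms, obtained from del Pezzo surfaces of degree one, with the degree formula for Heegner divisors.
The same argument shows that the moduli space is birational to a projective variety with terminal singularities and trivial canonical class.
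\end{abstract}

\maketitle

\section{Introduction}

Complex K3 surfaces with a primitive polarization of degree $2d$ are parametrized by an irreducible quasi-projective variety $\calF_{2d}$ of dimension $19$.
A basic question on these varieties asks how their birational type changes with $d$.
In many small degrees, the general surface has an explicit projective model and $\calF_{2d}$ is unirational; see for instance \cite{Muk88,Men26}.

Large degrees are studied through modular forms.
Following work of Kond\=o \cite{Kon93,Kon99}, Gritsenko, Hulek and Sankaran showed that $\calF_{2d}$ is of general type for every $d>61$ \cite{GHS07}.
Their cusp forms are quasi-pullbacks of the Borcherds form of weight $12$.
For eleven smaller values of $d$, the first of which is $d=40$, this construction gives a canonical form but no cusp form of lower weight.
In these cases the Kodaira dimension is nonnegative, and its value has remained open.

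The difficulty lies in bounding the Kodaira dimension from above.
For this purpose one has to control all modular forms which vanish to high order along the $(-2)$-divisor, whether or not they are Borcherds products.
Covering families of curves would give such control, but we know of no projective model in these degrees from which to construct them.

In this paper we determine the Kodaira dimension for $d=40$.
Our first main result says that every pluricanonical form on $\calF_{80}$ is a constant multiple of a power of the known canonical form; see Theorem \ref{main:kodaira}.
Since the inequalities in its proof are strict, we also obtain a minimal model with trivial canonical class; see Theorem \ref{main:minimal}.
Both results rest on Theorem \ref{main:slope}, which bounds the weight of an orthogonal modular form from below in terms of a configuration of vectors in a definite lattice.

\section{Main results}

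\subsection{Orthogonal modular varieties}

We reverse the sign of the intersection form, so that $E_8$ is positive definite and a \emph{root} is a lattice vector of norm $2$.
The hyperbolic plane is denoted by $U$.
Let $T$ be an even lattice of signature $(n,2)$ with $n\geq3$, and let $\calD_T$ be a connected component of
\[
\{[Z]\in\bbP(T\otimes\bbC)\mid (Z,Z)=0,\ (Z,\overline Z)<0\}.
\]
Let $\Gamma_T$ be the group of isometries of $T$ which preserve $\calD_T$ and act trivially on $T^\vee/T$.
A \emph{modular form of weight $k$ for $T$} is a $\Gamma_T$-invariant holomorphic function on the cone over $\calD_T$ which is homogeneous of degree $-k$.
Characters are trivial unless they are mentioned.
By the Torelli theorem, the moduli space of quasi-polarized K3 surfaces of degree $2d$ is
\[
\calF_{2d}=\Gamma_{L_{2d}}\backslash\calD_{L_{2d}},\qquad L_{2d}=2U\oplus2E_8\oplus\langle2d\rangle .
\]

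\subsection{Kodaira dimension}

Let $X$ be a smooth projective variety birational to $\calF_{80}$.

\begin{thm}\label{main:kodaira}
We have $h^0(X,mK_X)=1$ for every $m\geq1$.
In particular, $\calF_{80}$ has Kodaira dimension zero.
\end{thm}

\begin{thm}\label{main:minimal}
For every divisor $A$ on $X$, the numbers $h^0(X,mK_X+A)$ with $m\geq1$ are bounded.
The variety $\calF_{80}$ is birational to a projective variety $X'$ with $\bbQ$-factorial terminal singularities and $K_{X'}\sim0$.
\end{thm}

\begin{rem}
By \cite{GHS07,PS10}, the variety $\calF_{2d}$ is of general type if $d>61$ or $d\in\{46,50,52,54,57,58,60\}$, and its Kodaira dimension is nonnegative if
\begin{equation}\label{eq:eleven}
d\in\{40,42,43,48,49,51,53,55,56,59,61\}.
\end{equation}
The inequality $h^0(X,mK_X)\geq1$ is thus due to Gritsenko--Hulek--Sankaran.
The closest earlier upper bound is due to Peterson \cite[Theorem 3.25]{Pet15}.
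He obtained $\kappa(\calF_{2d})<19$ for seven of the values \eqref{eq:eleven}, including $d=40$, assuming that the effective cone is generated by a specified list of Noether--Lefschetz divisors.
We make no assumption on the effective cone.
For the analogous problem on the moduli space of principally polarized abelian sixfolds, see Wang \cite{Wan26}.
\end{rem}

\subsection{Slopes}

For $y\in T\otimes\bbQ$ with $y^2>0$, put $T_y=T\cap y^\perp$, and let $\calD_y\subset\calD_T$ be the divisor $(y,Z)=0$.
We call $\calD_y$ a \emph{mirror} if $y$ can be chosen to be a root of $T$.

\begin{defn}
For a nonzero modular form $F$, let $m(F)$ be the least order of vanishing of $F$ along a mirror.
The \emph{slope} $s(T)$ is the infimum of $k/m(F)$ over all nonzero modular forms $F$ for $T$ with $m(F)>0$, where $k$ is the weight of $F$.
\end{defn}

\begin{thm}\label{main:slope}
Let $N$ be a positive definite even lattice.
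Let $\iota\colon E_8\to N$ be an injective homomorphism of groups whose adjoint $\iota^*\colon N\to E_8$ satisfies $\tr(\iota^*\iota)\leq24$.
Let $R$ be a set of roots of $N$ such that
\begin{enumerate}
\item the vectors $\iota^*\alpha$ with $\alpha\in R$ have norm $4$ or $6$, and no two of them agree up to sign;
\item $\iota(E_8)$ and $R$ span $N\otimes\bbQ$.
\end{enumerate}
Put $c(\alpha)=\frac12(\iota^*\alpha)^2-1$.
Then $s(2U\oplus N)\geq12+\sum_{\alpha\in R}c(\alpha)$.
\end{thm}

We prove this theorem in Section \ref{sec:jacobi} and apply it to eight lattices of signature $(17,2)$ in Section \ref{sec:three}.
In Sections \ref{sec:two} and \ref{sec:kodaira}, a count of degrees then shows that a modular form on $\calF_{80}$ with $k\leq19\,m(F)$ vanishes along every component of the known canonical divisor.
Theorems \ref{main:kodaira} and \ref{main:minimal} follow from this.

Eisenstein degrees were used to exclude pluricanonical forms by Peterson \cite[Theorem 3.21]{Pet15} and Barros \cite{Bar25}.
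Extremality of individual Noether--Lefschetz divisors is studied in \cite{BFZ25}.
The strategy of forcing each component of a canonical divisor into the base locus is familiar from moduli of curves; see \cite{FV12}.

\section{Slopes and Heegner divisors}\label{sec:heegner}

We use the following standard facts on even lattices $T$ of signature $(n,2)$ whose discriminant group has at most two generators and for which $n\geq17$.
Such a lattice contains $2U$, is determined by its signature and discriminant form, and every automorphism of its discriminant form lifts to $T$ \cite[\S\S1.13--1.14]{Nik80}.
By Eichler's criterion, two primitive vectors of $T^\vee$ with the same norm and the same class modulo $T$ are $\Gamma_T$-equivalent \cite[Lemma 7.5]{GHS13}.

\subsection{Restriction to a Heegner divisor}

We write $\ord_yF$ for the order of $F$ along $\calD_y$.

\begin{lem}\label{lem:restriction}
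Let $F$ be a nonzero modular form of weight $k$ for $T$.
Then
\[
\ord_yF\geq s(T_y)\,m(F)-k .
\]
\end{lem}

\begin{proof}
Put $\mu=\ord_yF$.
Every element of $\Gamma_{T_y}$ extends to an element of $\Gamma_T$ fixing $y$.
Hence the restriction of $F/(y,Z)^\mu$ to $\calD_y$ is a nonzero modular form of weight $k+\mu$ for $T_y$.
It vanishes to order at least $m(F)$ along the mirrors of $T_y$, because a root of $T_y$ is a root of $T$.
\end{proof}

\subsection{Degrees of Heegner divisors}

We write $[A,B,C]$ for the lattice with Gram matrix $\left(\begin{smallmatrix}2A&B\\B&2C\end{smallmatrix}\right)$.
For $\Lambda=[A,B,C]$ with $\Delta=B^2-4AC>0$, put
\[
T_\Lambda=U\oplus2E_8\oplus\Lambda .
\]
This lattice has signature $(18,2)$, and its discriminant group $\Lambda^\vee/\Lambda$ has order $\Delta$.
For a class $\gamma\in T_\Lambda^\vee/T_\Lambda$ and a positive number $n\equiv\gamma^2/2\pmod1$, set
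\[
H(n,\gamma)=\frac12\sum_{y\in\gamma,\ y^2=2n}\calD_y .
\]
Let $P(n,\gamma)$ be the part of this sum over the vectors $y$ which are primitive in $T_\Lambda^\vee$.
The divisor $H(1,0)$ is the reduced sum of the mirrors.
The sum of the $P(n,\gamma)$ over a set of classes stable under $\gamma\mapsto-\gamma$ is also reduced.

The degree of an invariant divisor is the volume of its image in $\Gamma_{T_\Lambda}\backslash\calD_{T_\Lambda}$, with the usual orbifold weights.
It can be normalized so that $\deg\Div F=k$ for every nonzero modular form $F$ of weight $k$ \cite{Bru04}.
Then $-2\deg H(n,\gamma)$ is the $(n,\gamma)$-th coefficient of the Eisenstein series of weight $10$ attached to $T_\Lambda$ \cite{BKh03,Kud03}.
By the formula for these coefficients \cite{BKs01}, this means that
\begin{equation}\label{eq:eisenstein}
\deg H(n,\gamma)=\frac{(2\pi)^{10}}{2\cdot9!}\,\frac{n^9}{\sqrt\Delta}
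\sum_{c\geq1}c^{-20}\sum_{a\in(\bbZ/c\bbZ)^\times}\ \sum_{x\in T_\Lambda/cT_\Lambda}
\ee\Bigl(\frac ac\Bigl(\frac{(x+\gamma)^2}{2}-n\Bigr)\Bigr),
\end{equation}
where $\ee(t)=\exp(2\pi\sqrt{-1}\,t)$.

\begin{lem}\label{lem:degree}
We have $\deg H(n,\gamma)\geq\deg P(n,\gamma)\geq131.8\,n^9/\sqrt\Delta$.
\end{lem}

\begin{proof}
The innermost sum in \eqref{eq:eisenstein} is a product of a Gauss sum over the unimodular lattice $U\oplus2E_8$, of absolute value $c^9$, and a sum of $c^2$ roots of unity.
Hence the series differs from $1$ by at most
\[
\sum_{c\geq2}\varphi(c)c^{-9}=\zeta(8)/\zeta(9)-1<0.0021 .
\]
Since $(2\pi)^{10}/(2\cdot9!)=132.13\ldots$, the number $\sqrt\Delta\,n^{-9}\deg H(n,\gamma)$ lies between $131.85$ and $132.5$.

An imprimitive vector has the form $jy'$ with $j\geq2$, where $y'$ has norm $2n/j^2$ and lies in one of at most $j^2$ classes.
These vectors contribute at most $132.5\sum_{j\geq2}j^{-16}<0.01$ to that number.
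\end{proof}

\section{Estimates for Jacobi forms}\label{sec:jacobi}

\subsection{Auxiliary lemmas}

Let $G$ be a self-adjoint endomorphism of $E_8$ such that $(x,Gx)$ is even for all $x\in E_8$.
It need not be definite.
A \emph{weak Jacobi form of weight $k$ and index $G$} is a holomorphic function $\psi$ on $\mathfrak H\times(E_8\otimes\bbC)$ which satisfies
\begin{align*}
\psi\Bigl(\frac{a\tau+b}{c\tau+d},\frac z{c\tau+d}\Bigr)&=(c\tau+d)^k\,\ee\Bigl(\frac{c\,(z,Gz)}{2(c\tau+d)}\Bigr)\psi(\tau,z),\\
\psi(\tau,z+x\tau+x')&=\ee\bigl(-\tfrac12(x,Gx)\tau-(x,Gz)\bigr)\psi(\tau,z)
\end{align*}
for $\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in\mathrm{SL}_2(\bbZ)$ and $x,x'\in E_8$, and whose Fourier expansion contains no negative power of $q=\ee(\tau)$.
Thus $\psi$ is a holomorphic function on $\{|q|<1\}\times\Hom(E_8,\bbC^\times)$.
Set
\[
\chi(\psi)=k+\tfrac12\tr G .
\]
This number is additive under products.

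Recall from \cite[\S9]{EZ85} the weak Jacobi form $\phi_{-2,1}(\tau,u)$ in one variable.
Its divisor is twice the locus $u\in\bbZ+\bbZ\tau$, and its $q^0$-term is $\ee(u)-2+\ee(-u)$.
For $b\in E_8$, the function $\theta_b(\tau,z)=\phi_{-2,1}(\tau,(b,z))$ has weight $-2$ and index $2\,b\otimes b$.
Therefore
\[
\chi(\theta_b)=b^2-2,\qquad\chi(\eta^{24})=12,
\]
where $\eta$ is the Dedekind function.

\begin{lem}\label{lem:weak}
Every nonzero weak Jacobi form $\psi$ satisfies $\chi(\psi)\geq0$.
\end{lem}

\begin{proof}
The tensors $\beta\otimes\beta$, where $\beta$ runs over the roots of $E_8$, span the space of symmetric tensors; the roots of $A_8\subset E_8$ already do so.
Hence there are integers $e>0$, $e_\beta$ and $e'$ such that
\[
g=\psi^e\,\eta^{-24e'}\prod_\beta\theta_\beta^{\,e_\beta}
\]
has weight $0$ and index $0$.
Since $\chi(\theta_\beta)=0$, we have $e\chi(\psi)=12e'$.
It suffices to prove $e'\geq0$.

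The function $g$ depends only on the isomorphism class of the pair $(C,\rho)$, where $C=\bbC/(\bbZ+\bbZ\tau)$ and $\rho\colon E_8\to C$ is the homomorphism $x\mapsto(x,z)$.
It is holomorphic at every pair for which $\ker\rho$ contains no root.

Let $S$ be the blow-up of $\bbP^2$ at eight points of a smooth cubic $C$.
Identify $K_S^\perp\subset\Pic S$ with $E_8$, up to the sign of the form.
Restriction of line bundles gives $\rho\colon E_8\to\Pic^0C$.
This homomorphism is determined by the differences of the eight points and by the class of $\mathcal O_C(1)$ minus the first three of them.
Since $\Pic^0C$ is divisible, the general pair $(C,\rho)$ arises in this way.
For a general cubic and general points on it, $S$ is a del Pezzo surface of degree one, and $|-K_S|$ is a pencil of irreducible curves with exactly twelve singular members, each having one node; see \cite[Chapter 8]{Dol12}.
We may therefore choose such an $S$ with $g(C,\rho)\neq0,\infty$.

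We claim that a root $\beta\in K_S^\perp$ restricts nontrivially to every member of the pencil.
The class $\beta-K_S$ is represented by a $(-1)$-curve $\Gamma$ with $-K_S\cdot\Gamma=1$.
If $\Gamma$ passed through the base point $o$, then the member through a second point of $\Gamma$ would contain $\Gamma$, which is impossible.
Hence $\Gamma$ meets each member at one smooth point $p\neq o$, and $\beta$ restricts to the nontrivial class $p-o$.

Evaluating $g$ on the smooth members, we obtain a nonzero holomorphic function on $\bbP^1$ minus twelve points.
Near each of these points, $q$ is a local coordinate, the Jacobian of the member is $\bbC^\times/q^\bbZ$, and $\rho$ lifts to a family in $\Hom(E_8,\bbC^\times)$ which is holomorphic at $q=0$.
Along this family, $\psi$ is holomorphic at $q=0$, and each $\theta_\beta$ is a unit by the claim.
Thus $g$ is a rational function on $\bbP^1$ of order at least $-e'$ at each of the twelve points.
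The sum of its orders is zero, so $e'\geq0$.
\end{proof}

\begin{rem}
For Weyl invariant forms of scalar index $t$, Lemma \ref{lem:weak} is the bound $k\geq-4t$ proposed by Sun and Wang \cite{SW21}; for the ring of these forms, see Sakai \cite{Sak24}.
We need the lemma for indices which are not scalar.
\end{rem}

\begin{cor}\label{cor:weak}
Let $\psi=O(q^A)$ be a nonzero weak Jacobi form.
Let $b_1,\ldots,b_r\in E_8$ be primitive and pairwise nonproportional, and suppose that $\psi$ vanishes to order at least $\mu_j$ along $(b_j,z)=0$.
Then
\[
\chi(\psi)\geq12A+\sum_j\mu_j\bigl(\tfrac12b_j^2-1\bigr).
\]
\end{cor}

\begin{proof}
Since $(b_j,E_8)=\bbZ$, the function $\psi$ vanishes to the same order along the whole locus $(b_j,z)\in\bbZ+\bbZ\tau$.
These loci have no common component.
Hence $\psi^2\eta^{-48A}\prod_j\theta_{b_j}^{-\mu_j}$ is holomorphic on $\{|q|<1\}\times\Hom(E_8,\bbC^\times)$ outside a subset of codimension two.
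It is therefore a weak Jacobi form, and Lemma \ref{lem:weak} applies to it.
\end{proof}

\subsection{A lower bound for the slope}

The first step below is the familiar use of the symmetry of a Fourier--Jacobi expansion, as in \cite{Aok00}.
In the second step we take a Taylor coefficient, which raises the weight.
The third step shows that invariance under reflections compensates for this increase.

\begin{proof}[Proof of Theorem \ref{main:slope}]
Let $F$ be a nonzero modular form of weight $k$ for $2U\oplus N$, and put $m=m(F)$.
In tube domain coordinates $(\tau,Z,\omega)$ with $Z\in N\otimes\bbC$, write
\[
F=\sum_{n,t'\geq0}\ \sum_{l\in N^\vee}a(n,l,t')\,q^n\,\ee((l,Z))\,p^{t'},\qquad p=\ee(\omega).
\]
Let $\phi(\tau,Z)p^t$ be the first nonzero term in powers of $p$.
Then $\phi$ is a Jacobi form of weight $k$ and index $t$ for $N$.
For each root $\alpha\in N$, it is invariant under the reflection in $\alpha$ and vanishes to order at least $m$ along $(\alpha,Z)=0$.

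\emph{Step 1.}
The divisor $\tau=\omega$ is a mirror, and its reflection interchanges $q$ and $p$.
Hence, for fixed $l$ and $h$, the polynomial $\sum_{n+t'=h}a(n,l,t')q^np^{t'}$ is divisible by $(qp)^t(q-p)^m$.
It vanishes unless $h\geq2t+m$.
Therefore $\phi=O(q^{t+m})$.

\emph{Step 2.}
Choose $\alpha_1,\ldots,\alpha_r\in R$ forming a basis of $N\otimes\bbQ$ modulo the span of $\iota(E_8)$.
Use the coordinates $Z=\iota z+\sum_jw_j\alpha_j$, and expand
\[
\phi=\sum_{\mathbf a}\psi_{\mathbf a}(\tau,z)\,w^{\mathbf a},\qquad\mathbf a=(a_1,\ldots,a_r).
\]
Fix $\mathbf a$ with $\psi=\psi_{\mathbf a}\neq0$ for which $|\mathbf a|=\sum a_j$ is minimal.
Comparing the terms of lowest degree in $w$ in the transformation laws of $\phi$, we see that $\psi$ is a weak Jacobi form of weight $k+|\mathbf a|$ and index $t\,\iota^*\iota$.
Moreover, $\psi=O(q^{t+m})$, and $\psi$ is divisible by $(\iota^*\alpha,z)^m$ for every $\alpha\in R$.

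\emph{Step 3.}
Put $b_j=\iota^*\alpha_j$.
We claim that $\psi$ is divisible by $(b_j,z)^{m+a_j}$.
The holomorphic function $\phi'=\phi/(\alpha_j,Z)^m$ vanishes to order $|\mathbf a|$ along $\{w=0\}$.
It is invariant up to sign under the reflection in $\alpha_j$.
Hence it vanishes to the same order along the reflected subspace
\[
\{w_j+(b_j,z)=0,\ w_i=0\text{ for }i\neq j\}.
\]
It follows that the coefficient of $\prod_{i\neq j}w_i^{a_i}$ in $\phi'$, which is a function of $(\tau,z,w_j)$, is divisible by $w_j^{a_j}(w_j+(b_j,z))^{a_j}$.
So the coefficient of $w^{\mathbf a}$ in $\phi'$ is divisible by $(b_j,z)^{a_j}$.
By the minimality of $|\mathbf a|$, the function $\psi$ equals this coefficient times $(b_j,z)^m$.
This proves the claim.

Vectors of norm $4$ or $6$ in $E_8$ are primitive, and two of them are proportional only if they agree up to sign.
Since $c(\alpha_j)\geq1$, Corollary \ref{cor:weak} gives
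\[
k+|\mathbf a|+12t\geq\chi(\psi)\geq12(t+m)+m\sum_{\alpha\in R}c(\alpha)+|\mathbf a| .
\]
The terms $|\mathbf a|$ and $12t$ cancel, and the theorem follows.
\end{proof}

\section{Slopes in Picard rank three}\label{sec:three}

For a positive integer $\ell$, put
\[
M_\ell=U\oplus2E_8\oplus\langle-2\ell\rangle .
\]
The corresponding modular variety parametrizes elliptic K3 surfaces polarized by $U\oplus\langle-2\ell\rangle$; see \cite{FM20}.
If $N$ is a positive definite even lattice of rank $15$ whose discriminant group is cyclic of order $2\ell$, with a generator of norm $-1/2\ell$ modulo $2$, then $2U\oplus N\cong M_\ell$.

\begin{prop}\label{prop:three}
We have $s(M_\ell)\geq\sigma_\ell$ in the following cases:
\[
\begin{array}{c|cccccccc}
\ell&121&71&70&69&65&60&58&53\\\hline
\sigma_\ell&20&21&21&22&22&22&23&24
\end{array}
\]
\end{prop}

The rest of this section constructs the data $(N,\iota,R)$ of Theorem \ref{main:slope} for these values of $\ell$.
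Let $e_1,\ldots,e_8$ be an orthonormal basis.
We realize $E_8$ as the set of vectors in $\bbZ^8$ with even coordinate sum, together with the vectors in $(\frac12+\bbZ)^8$ with odd coordinate sum.

\subsection{The case $\ell=121$}

The endomorphism $G=\diag(5,1,3,3,3,3,3,3)$ defines an even form on $E_8$ and has trace $24$.
Consider the following vectors of norm $4$ in $E_8$:
\begin{align*}
b_1&=(1,0,0,0,-1,1,-1,0),& b_2&=(1,0,1,-1,0,-1,0,0),\\
b_3&=(1,0,0,0,0,1,1,1),& b_4&=(1,0,1,1,1,0,0,0),\\
b_5&=(1,0,0,0,0,1,-1,-1),& b_6&=(1,0,0,0,-1,1,0,1),\\
b_7&=\tfrac12(1,-1,1,-3,1,-1,-1,1).
\end{align*}
For $i<j$, the product $(b_i,b_j)$ is $3$ if $ij\in\{15,16,27,36\}$, is $1$ if $ij\in\{13,24,34,45,56\}$, and is $0$ otherwise.

Let $N$ be the direct sum of a copy $\iota(E_8)$ of the group $E_8$ and the free group on $\alpha_1,\ldots,\alpha_7$.
Define an even form on $N$ by
\[
(\iota x,\iota x')=(x,Gx'),\qquad(\iota x,\alpha_j)=(x,b_j),\qquad\alpha_j^2=2,
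\]
with $(\alpha_i,\alpha_j)=1$ for $ij\in\{15,16,27,36\}$ and $(\alpha_i,\alpha_j)=0$ for the other pairs $i<j$.
Then $\iota^*\iota=G$ and $\iota^*\alpha_j=b_j$.

The matrix $\bigl(3(\alpha_i,\alpha_j)-(b_i,b_j)\bigr)$ is the Cartan matrix of $E_6\oplus A_1$, and
\[
3G^{-1}=1-\tfrac25\,e_1\otimes e_1+2\,e_2\otimes e_2 .
\]
Hence the projections of the $\alpha_j$ to $\iota(E_8)^\perp$ have Gram matrix $Q/3$, where
\[
Q=\bigl(E_6\oplus\langle\tfrac32\rangle\bigr)+\tfrac25\,u\otimes u,\qquad u=(1,1,1,1,1,1,\tfrac12).
\]
In particular, $N$ is positive definite.
The entries of the inverse Cartan matrix of $E_6$ add up to $78$, so
\[
\det N=5\cdot3^6\cdot3^{-7}\cdot\tfrac92\Bigl(1+\tfrac25\bigl(78+\tfrac16\bigr)\Bigr)=242 .
\]
In the same way, the sublattice obtained by omitting $\alpha_7$ has determinant $5\cdot3\,(1+\frac25\cdot78)=483$.
The dual basis vector corresponding to $\alpha_7$ therefore has norm $483/242\equiv-1/242\pmod2$, and it generates $N^\vee/N$.
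Thus $2U\oplus N\cong M_{121}$.

The vector $\alpha_8=\alpha_7+\iota(e_2+e_4)$ is another root, and $\iota^*\alpha_8=\frac12(1,1,1,3,1,-1,-1,1)$ has norm $4$.
Theorem \ref{main:slope} with $R=\{\alpha_1,\ldots,\alpha_8\}$ gives $s(M_{121})\geq20$.

\subsection{The remaining cases}

Extend $e_1,\ldots,e_8$ by $f_1,\ldots,f_8$ to an orthonormal basis of $\bbQ^{16}$.
Put $I_1=\emptyset$, and let $I_2,\ldots,I_8\subset\{1,\ldots,8\}$ be given by Table \ref{table:sets}.
In each row, every $I_j$ has even cardinality and every index lies in an even number of the $I_j$.
Define
\[
s_j=\frac12\sum_{i=1}^8e_i-\sum_{i\in I_j}e_i,\qquad
\iota(x)=x-\sum_{j=1}^8(s_j,x)f_j\quad(x\in E_8).
\]
By the two parity conditions, $\iota$ sends the integral vectors of $E_8$ into the root lattice $D_{16}$ and the others into $(\frac12+\bbZ)^{16}$.
Hence $N_0=D_{16}+\iota(E_8)$ is an even unimodular lattice.

Let $(a_1,\ldots,a_8)=(4,2,2,2,1,1,0,0)$, and put
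\[
z=\sum_ja_js_j,\qquad u=z+\sum_ja_jf_j .
\]
The vector $z$ is listed in Table \ref{table:sets}, and $u^2=z^2+30=2\ell$.
The vector $u$ lies in $D_{16}$ and is orthogonal to $\iota(E_8)$.
It is primitive in $N_0$ because $(u,f_5+f_7)=1$.
Therefore $N=N_0\cap u^\perp$ contains $\iota(E_8)$ and satisfies $2U\oplus N\cong M_\ell$.
The adjoint of $\iota$ is given by $\iota^*e_i=e_i$ and $\iota^*f_j=-s_j$, so that $\tr(\iota^*\iota)=8+8\cdot2=24$.

\begin{table}[htbp]
\centering
\caption{The sets $I_j$ and the vector $z$}\label{table:sets}
\renewcommand{\arraystretch}{1.15}
\begin{tabular}{clllllllc}
\toprule
$\ell$&$I_2$&$I_3$&$I_4$&$I_5$&$I_6$&$I_7$&$I_8$&$z$\\
\midrule
71&3568&48&78&25&2678&13&14&$(6,4,4,4,3,3,3,-1)$\\
70&28&58&67&13&145678&23&48&$(4,4,5,5,3,3,3,1)$\\
69&28&38&4678&15&1678&23&45&$(4,4,4,4,5,3,3,-1)$\\
65&35&46&78&1256&1278&13&14&$(4,4,4,4,3,3,3,3)$\\
60&1278&78&2568&34&5678&13&47&$(4,2,5,5,3,3,1,-1)$\\
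58&28&47&5678&13&145678&23&78&$(4,4,5,3,3,3,1,1)$\\
53&35&46&78&123456&123478&13&14&$(4,4,2,2,3,3,3,3)$\\
\bottomrule
\end{tabular}
\end{table}

We use two kinds of roots of $N$.
The \emph{pure} roots are
\begin{equation}\label{eq:pure}
f_2-f_3,\quad f_2-f_4,\quad f_3-f_4,\quad f_5-f_6,\quad f_7-f_8,\quad f_7+f_8 .
\end{equation}
The vector $\iota^*(f_j-f_{j'})$ has entries $\pm1$ on the symmetric difference $I_j\triangle I_{j'}$ and $0$ elsewhere.
For $\iota^*(f_7+f_8)$ the same holds with the complement of $I_7\triangle I_8$.
This gives the values $c(\alpha)$ in the second column of Table \ref{table:roots}.
The \emph{mixed} roots are those in the third column.
Each has the form $e_i-f_j$ with $z_i=a_j$ and $i\notin I_j$, or $e_i+f_j$ with $z_i=-a_j$ and $i\in I_j$.
Its image under $\iota^*$ has the entry $\frac32$ in position $i$ and $\pm\frac12$ elsewhere, so $c(\alpha)=1$.

\begin{table}[htbp]
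\centering
\caption{The roots used in Theorem \ref{main:slope}}\label{table:roots}
\renewcommand{\arraystretch}{1.15}
\begin{tabular}{cclc}
\toprule
$\ell$&$c(\alpha)$ for \eqref{eq:pure}&Mixed roots&$\sum c(\alpha)$\\
\midrule
71&$1,1,0,1,0,2$&$e_2-f_1,\ e_3-f_1,\ e_4-f_1,\ e_8+f_6$&9\\
70&$0,1,1,2,1,1$&$e_1-f_1,\ e_2-f_1,\ e_8-f_5$&9\\
69&$0,1,1,1,1,1$&$e_1-f_1,\ e_2-f_1,\ e_3-f_1,\ e_4-f_1,\ e_8+f_6$&10\\
65&$1,1,1,1,0,2$&$e_1-f_1,\ e_2-f_1,\ e_3-f_1,\ e_4-f_1$&10\\
60&$0,1,1,2,1,1$&$e_1-f_1,\ e_2-f_3,\ e_7-f_5,\ e_8+f_6$&10\\
58&$1,1,1,2,1,1$&$e_1-f_1,\ e_2-f_1,\ e_7-f_5,\ e_8-f_5$&11\\
53&$1,1,1,1,0,2$&$e_1-f_1,\ e_2-f_1,\ e_3-f_3,\ e_3-f_4,\ e_4-f_2,\ e_4-f_4$&12\\
\bottomrule
\end{tabular}
\end{table}

Let $R$ consist of the mixed roots and the pure roots with $c(\alpha)>0$.
In each row, the images of these pure roots have distinct supports.
The images of the mixed roots are half-integral and are distinguished by the position of $\frac32$ and by $s_j$.
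Thus condition (1) of Theorem \ref{main:slope} holds.

It remains to check condition (2).
A vector of $\bbQ^{16}$ orthogonal to $\iota(E_8)$ has the form $\sum_jx_j(s_j+f_j)$.
Suppose that it is also orthogonal to $R$.
The pure roots give $x_2=x_3=x_4$, $x_5=x_6$ and $x_8=-x_7$.
For $\ell=70,69,60,58$ they also give $x_7=0$, and the first two mixed roots give
\[
x_1=3x_2-2x_5=x_2+2x_5 .
\]
For $\ell=71,65,53$, the mixed roots involving $e_2,e_3,e_4$ give
\[
x_1=3x_2-2x_5=x_2+2x_5+2x_7=x_2+2x_5-2x_7 .
\]
In both cases $(x_j)$ is proportional to $(a_j)$, which proves (2).
This completes the proof of Proposition \ref{prop:three}.\qed

\section{Slopes in Picard rank two}\label{sec:two}

\subsection{The basic inequality}

Let $T=T_\Lambda$ be as in Section \ref{sec:heegner}.
We say that a class $\gamma\in T^\vee/T$ has \emph{type $\ell$} if $2\gamma\neq0$ and $\gamma$ contains a primitive vector $y$ of norm $2\ell/\Delta$ with $T_y\cong M_\ell$.
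By Eichler's criterion, every primitive vector of that norm in $\gamma$ then has this property.
The set of classes of type $\ell$ is stable under the automorphisms of the discriminant form.

Such classes arise as follows.
Let $\xi=(\xi_1,\xi_2)\in\Lambda$ be primitive with $\xi^2=-2\ell$.
Let $y_\xi\in\Lambda^\vee$ be the vector with coordinates $(-\xi_2,\xi_1)$ in the dual basis.
It is primitive, has norm $2\ell/\Delta$, and satisfies $T_{y_\xi}=U\oplus2E_8\oplus\bbZ\xi\cong M_\ell$.

\begin{lem}\label{lem:basic}
For each $\ell$ in Proposition \ref{prop:three}, choose a set of $\nu_\ell\geq0$ classes of type $\ell$ which is stable under $\gamma\mapsto-\gamma$.
Let $F$ be a nonzero modular form of weight $\kappa m$ for $T_\Lambda$, where $0<m\leq m(F)$.
Then
\begin{equation}\label{eq:divisor}
\frac1m\Div F\geq H(1,0)+\sum_\ell(\sigma_\ell-\kappa)\sum_\gamma P(\ell/\Delta,\gamma),
\end{equation}
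where $\gamma$ runs over the chosen classes of type $\ell$.
Consequently,
\begin{equation}\label{eq:basic}
\kappa\geq\frac{131.8}{\sqrt\Delta}\Bigl(1+\sum_\ell\nu_\ell\,(\sigma_\ell-\kappa)\,(\ell/\Delta)^9\Bigr).
\end{equation}
\end{lem}

\begin{proof}
By Lemma \ref{lem:restriction} and Proposition \ref{prop:three}, $F$ vanishes to order at least $(\sigma_\ell-\kappa)m$ along each component of $P(\ell/\Delta,\gamma)$.
Different values of $\ell$ give different components, since the norms of the primitive vectors differ.
None of these components is a mirror.
Indeed, the primitive dual vector defining a mirror is a root or half a root, so its class is killed by $2$.
This proves \eqref{eq:divisor}.
Since $\Div F$ is effective, we may omit the terms with $\sigma_\ell<\kappa$ from \eqref{eq:divisor}.
Taking degrees and using Lemma \ref{lem:degree}, we obtain \eqref{eq:basic}.
\end{proof}

Taking $\nu_\ell=0$ for all $\ell$, we obtain the following.

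\begin{cor}\label{cor:small}
If $\Delta\leq48$, then $s(T_\Lambda)\geq131.8/\sqrt{48}>19$.
\end{cor}

\subsection{The case of discriminant $121$}

\begin{lem}\label{lem:121}
For $\Lambda=[40,11,0]$, we have $s(T_\Lambda)\geq19.85$.
\end{lem}

\begin{proof}
If $11\nmid A$, the discriminant group of $[A,11,0]$ is generated by the second dual basis vector $g$, of norm $-2A/121$.
Hence all quadratic nonresidues $A$ modulo $11$ give isometric lattices $T_{[A,11,0]}$.
The integers $40$, $2$, $7$, $-69$, $-70$, $-71$ are nonresidues.
Taking $A=-\ell$ and $\xi=(1,0)$, we may choose $\nu_{69}=\nu_{70}=\nu_{71}=2$.

For $A=2$ and $A=7$, the vector $\xi=(11,-A-1)$ is primitive of norm $-242$, and $(y_\xi,g)=(1-A)/11$.
Thus the class of $y_\xi$ has order $11$ and type $121$.
The residue
\[
\frac{(y_\xi,g)^2}{g^2}=-\frac{(1-A)^2}{2A}\pmod{11}
\]
depends only on the class of $\pm y_\xi$, and not on the generator $g$.
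It is $8$ for $A=2$ and $10$ for $A=7$.
We may therefore choose $\nu_{121}=4$.

If $\kappa\leq19.85$, then the right-hand side of \eqref{eq:basic} is at least
\[
\frac{131.8}{11}\bigl(1+4\cdot0.15+2\cdot1.15\,(0.00824+0.00725)+2\cdot2.15\cdot0.00637\bigr)>19.9 ,
\]
a contradiction.
\end{proof}

\section{The Kodaira dimension}\label{sec:kodaira}

\subsection{The canonical divisor}

Let $\omega_1,\ldots,\omega_8$ be the fundamental weights of $E_8$ in Bourbaki's numbering, and put $v=\omega_4+\omega_7+\omega_8$.
This vector is primitive of norm $80$.
The roots orthogonal to it form a system of type $2A_2+A_1$, so there are $14$ of them.
We regard $L=L_{80}$ as the sublattice $2U\oplus2E_8\oplus\bbZ v$ of $2U\oplus3E_8$.

The Borcherds form of weight $12$ for $2U\oplus3E_8$ vanishes simply along the mirrors and nowhere else \cite{Bor95}.
Divide it by the seven linear forms defined by the pairs of roots orthogonal to $L$, and restrict to $\calD_L$, as in \cite{BKPS98}.
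The result is a cusp form $\Phi$ of weight $19$ and character $\det$ for $\Gamma_L$, and it defines a nonzero section of $K_X$ \cite[\S\S1, 6]{GHS07}.
By construction,
\[
\Div\Phi=\calH+\calE ,
\]
where $\calH$ is the reduced sum of the mirrors of $L$ and $\calE$ is effective.
The components of $\calE$ are the divisors $\calD_y$, where $y\in L^\vee$ is the projection of a root of $2U\oplus3E_8$ and $0<y^2<2$.

For $y\in L^\vee$ of positive norm, define $\Delta=80y^2$, and define $0\leq r\leq40$ by $y\equiv\pm\frac r{80}v\pmod L$.
Then $\Delta\equiv r^2\pmod{160}$.
As $40$ is not a square modulo $160$, the lattice $L^\vee$ does not contain half a root.
Hence $\calH$ and $\calE$ have no common component.

Suppose that $y$ is primitive, and put $C=(r^2-\Delta)/160$.
By Eichler's criterion, we may assume $\pm y=\frac r{80}v+e-Cf$, where $e,f$ is a standard basis of $U$.
The orthogonal complement of $y$ in $U\oplus\bbZ v$ has the basis $rf-v$, $e+Cf$.
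Therefore
\begin{equation}\label{eq:Ly}
L_y\cong T_\Lambda,\qquad\Lambda=[40,r,C].
\end{equation}

\begin{lem}\label{lem:components}
Let $\calD_y$ be a component of $\calE$, with $y$ primitive in $L^\vee$.
Then either $\Delta\leq48$, or $\Delta=121$ and $r\in\{11,21\}$, or $(r,\Delta)$ occurs in Table \ref{table:main}.
\end{lem}

\begin{proof}
A multiple $jy$ is the projection of a root.
If $|j|\geq2$, then $\Delta<40$.
Suppose that $y$ itself is the projection of a root, and let $x$ be the component of this root in the last copy of $E_8$.
Then $x\notin\bbZ v$ and $y^2=2-x^2+(x,v)^2/80$.
The right-hand side does not change if we replace $x$ by an element of $\pm x+\bbZ v$.
We may thus assume $(x,v)=r$.
Writing $x^2=2n$, we obtain $\Delta=r^2-160(n-1)$, and hence $1\leq n\leq10$.
Since $v$ is dominant, $r$ is at most the largest value of $(x',v)$ over the dominant weights $x'$ of norm $2n$.
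These values, and the resulting pairs with $\Delta\geq49$, are listed in Table \ref{table:weights}.
\end{proof}

\subsection{Vanishing along the canonical divisor}

\begin{prop}\label{prop:vanishing}
There exists $\varepsilon>0$ such that every nonzero modular form $F$ for $L$ with $m(F)>0$ and of weight at most $(19+\varepsilon)m(F)$ vanishes along every component of $\calE$.
\end{prop}

\begin{proof}
Put $m=m(F)$, and let $\kappa m$ be the weight of $F$.
Suppose that $F$ does not vanish along a component $\calD_y$ of $\calE$, where $y$ is primitive.
The restriction $F_y$ of $F$ to $\calD_y$ is then a nonzero modular form of weight $\kappa m$ for the lattice \eqref{eq:Ly}, and $m(F_y)\geq m$.
In each case of Lemma \ref{lem:components}, we bound $\kappa$ from below by a constant greater than $19$.
We may assume $\kappa<19.85$.

If $r$ is prime to $80$, the discriminant group of $[40,r,C]$ is generated by an element of norm $-80/\Delta$.
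Hence the two members of each of the pairs $r=7,23$; $r=9,39$; $r=27,37$; $r=11,21$ give isometric lattices.
In particular, Corollary \ref{cor:small} and Lemma \ref{lem:121} settle the cases $\Delta\leq48$ and $\Delta=121$.

For four of the other cases, we use the zeros of $F$ along the divisors of discriminant $121$.
By Lemmas \ref{lem:restriction} and \ref{lem:121},
\begin{equation}\label{eq:order121}
\ord_{y'}F\geq(19.85-\kappa)\,m
\end{equation}
for every primitive $y'\in\frac{r'}{80}v+L$ of norm $121/80$, where $r'\in\{11,21\}$.
Distinct vectors $y'$ of this kind define distinct divisors.
Choose the sign of $y$ so that $y\in\frac r{80}v+L$, and let $j\equiv rr'\pmod{80}$ with $|j|\leq40$.
Since $(y,L)=\bbZ$, the vectors $y'\in\frac{r'}{80}v+L$ with $(y,y')=j/80$ form a coset of $L_y$.
Orthogonal projection maps this coset bijectively onto a class $\gamma_{r'}\in L_y^\vee/L_y$.
The vector $y'$ has norm $121/80$ exactly when its projection has norm $2n$, where
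\[
n=\frac{121-j^2/\Delta}{160},
\]
and $y'$ is primitive if its projection is.
For $r=8,15,30,35$, we have $|j|=8,5,10,15$ respectively, for both values of $r'$.
The corresponding numbers $n$ are shown in Table \ref{table:main}.
By \eqref{eq:order121},
\begin{equation}\label{eq:extra}
\frac1m\Div F_y\geq2\,(19.85-\kappa)\bigl(P(n,\gamma_{11})+P(n,\gamma_{21})\bigr).
\end{equation}

In each of these four rows, $n$ differs from $1$, from $\frac14$, and from the numbers $\ell/\Delta$ of that row.
So the right-hand sides of \eqref{eq:divisor} and \eqref{eq:extra} have no common component, and we may add them.
Taking degrees, we obtain
\begin{equation}\label{eq:B}
\kappa\geq B(\kappa)=\frac{131.8}{\sqrt\Delta}\Bigl(1+\sum_\ell\nu_\ell\,(\sigma_\ell-\kappa)\,(\ell/\Delta)^9+4\,(19.85-\kappa)\,n^9\Bigr).
\end{equation}
In the rows where no $n$ is given, we omit the last term, and \eqref{eq:B} is \eqref{eq:basic}.

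\begin{table}[htbp]
\centering
\caption{The components of $\calE$ with $49\leq\Delta\leq105$}\label{table:main}
\renewcommand{\arraystretch}{1.15}
\begin{tabular}{cccclccc}
\toprule
$r$&$\Delta$&$\Lambda$&$\ell$&$\xi$&$\nu_\ell$&$n$&$B(19)>$\\
\midrule
$7,23$&49&$[40,7,0]$&65&$(1,-15)$&2&&$1000$\\
8&64&$[40,8,0]$&&&&$3/4$&$20.6$\\
32&64&$[6,8,0]$&58&$(1,-8)$&2&&$70$\\
15&65&$[40,15,1]$&&&&$49/65$&$20.7$\\
20&80&$[2,0,-10]$&58&$(4,3)$&2&&$21.2$\\
$9,39$&81&$[4,9,0]$&65&$(65,-29)$&2&&$26.6$\\
$27,37$&89&$[40,27,4]$&71&$(5,-21)$&2&&$21.2$\\
16&96&$[1,0,-24]$&71&$(5,2),\ (23,5)$&4&&$20.5$\\
24&96&$[3,0,-8]$&69&$(1,3),\ (19,12)$&4&&$21.6$\\
10&100&$[0,10,0]$&70&$(1,-7),\ (7,-1)$&4&&$20.5$\\
&&&60&$(1,-6),\ (6,-1),\ (2,-3),\ (3,-2)$&8&&\\
30&100&$[5,0,-5]$&65&$(6,7),\ (6,-7)$&4&$3/4$&$19.8$\\
35&105&$[7,7,-2]$&65&$(1,8)$&4&$26/35$&$19.02$\\
&&&53&$(1,-4)$&8&&\\
\bottomrule
\end{tabular}
\end{table}

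We now justify the numbers $\nu_\ell$ in Table \ref{table:main}.
The third column gives a lattice isometric to $[40,r,C]$, for the first value of $r$ in the row.
Each listed $\xi$ is a primitive vector of norm $-2\ell$ in that lattice.
For $r\neq35$, the classes of the vectors $\pm y_\xi$ are pairwise distinct, and $\nu_\ell$ is their number.
For $r=35$, the discriminant group is $\bbZ/3\bbZ\oplus\bbZ/5\bbZ\oplus\bbZ/7\bbZ$, and the sign can be changed on each summand separately.
The class of $y_\xi$ has order $21$ for $\ell=65$ and order $105$ for $\ell=53$.
Its orbit therefore has $4$ and $8$ elements, respectively.

The last column follows from Proposition \ref{prop:three} and Table \ref{table:powers}.
In the closest case $r=35$, it reads
\[
B(19)\geq\frac{131.8}{\sqrt{105}}\bigl(1+4\cdot3\cdot0.01335+8\cdot5\cdot0.002127+4\cdot0.85\cdot0.06888\bigr)>19.02 .
\]
In every row, $B$ is a decreasing affine function with $B(19)>19$.
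Thus \eqref{eq:B} bounds $\kappa$ from below by a constant greater than $19$.
Since there are finitely many cases, the proposition follows.
\end{proof}

\subsection{An application to pluricanonical forms}

\begin{lem}\label{lem:poles}
Let $f$ be a nonzero meromorphic modular form of weight $c\geq0$ for $L$ whose poles lie in the support of $\calE$.
Then $\Div f+(c/\varepsilon)\,\calE\geq0$.
In particular, $f$ is constant if $c=0$.
\end{lem}

\begin{proof}
Suppose that $f$ has a pole.
The components of $\calE$ form finitely many $\Gamma_L$-orbits.
Hence there is a smallest $\theta>0$ with $\Div f+\theta\calE\geq0$, and it is rational.
Write $\theta=a/b$ with positive integers $a,b$ and $a$ even.
Then $F=f^b\Phi^a$ is a holomorphic modular form of weight $19a+bc$ with $m(F)\geq a$.
By the minimality of $\theta$, it does not vanish along some component of $\calE$.
Proposition \ref{prop:vanishing} gives $19a+bc>(19+\varepsilon)a$, that is, $\theta<c/\varepsilon$.
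This proves the first assertion.
The second follows because holomorphic modular forms of weight $0$ are constant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main:kodaira}]
Restrict a section of $mK_X$ to the smooth locus of $\calF_{80}$ and pull it back to $\calD_L$.
It extends across the subset of codimension two which was removed, and gives a modular form $F$ of weight $19m$ and character $\det^m$.
The reflections in the roots of $L$ belong to $\Gamma_L$, so $\calD_L\to\calF_{80}$ is ramified along $\calH$.
Hence $\Div F\geq m\calH$.
The quotient $F/\Phi^m$ has weight $0$, trivial character, and poles only along $\calE$.
It is constant by Lemma \ref{lem:poles}.
Thus $h^0(X,mK_X)\leq1$, and equality holds because $\Phi^m$ defines a nonzero section.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main:minimal}]
After blowing up $X$ and pulling back $A$, we may assume that $X$ maps to the Baily--Borel compactification of $\calF_{80}$.
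Let $\lambda$ be the pullback to $X$ of the $\bbQ$-line bundle of modular forms of weight one.
It is big, so there is an integer $c>0$ such that $c\lambda$ is a line bundle and $c\lambda-A$ is effective.
It suffices to bound $h^0(X,mK_X+c\lambda)$.

As in the preceding proof, a section of $mK_X+c\lambda$ gives a modular form $F$ of weight $19m+c$ and character $\det^m$ with $\Div F\geq m\calH$.
Fix an even integer $a\geq c/\varepsilon$.
By Lemma \ref{lem:poles}, $F\Phi^{a-m}$ is a holomorphic modular form of weight $19a+c$.
The space of these forms is finite-dimensional and does not depend on $m$.
This proves the first assertion.

Since $K_X$ is effective, it follows that its numerical dimension in the sense of Nakayama \cite{Nak04} is zero.
By Druel \cite{Dru11}, the minimal model program with scaling terminates for a smooth projective variety with this property; see also \cite{Gon11}.
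Let $X'$ be the resulting $\bbQ$-factorial terminal model.
The divisor $K_{X'}$ is nef of numerical dimension zero, hence numerically trivial.
The canonical form defined by $\Phi$ has an effective divisor on $X'$, which must therefore be zero.
Thus $K_{X'}\sim0$.
\end{proof}

\begin{rem}
Sections \ref{sec:heegner}--\ref{sec:two} do not depend on the degree of the polarization.
The choice $d=40$ enters through Lemma \ref{lem:components} and Table \ref{table:main}.
For the other values in \eqref{eq:eleven}, the canonical divisor has different components, and we do not determine the Kodaira dimension in those cases.
\end{rem}

\appendix

\section{Finite checks}

This appendix records the numerical data used in Sections \ref{sec:two} and \ref{sec:kodaira}.

\medskip
\noindent\textbf{Dominant weights.}
The products of $v$ with $\omega_1,\ldots,\omega_8$ are $16,24,32,48,39,30,21,11$.
Table \ref{table:weights} lists the dominant weights of $E_8$ of norm $2n\leq20$ and their largest product with $v$.
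The last column gives all $r$ up to that bound for which $\Delta=r^2-160(n-1)$ is at least $49$.

\begin{table}[htbp]
\centering
\caption{The enumeration in Lemma \ref{lem:components}}\label{table:weights}
\renewcommand{\arraystretch}{1.1}
\begin{tabular}{clcl}
\toprule
$n$&Dominant weights&Largest product&$(r,\Delta)$\\
\midrule
1&$\omega_8$&11&$(7,49),\ (8,64),\ (9,81),\ (10,100),\ (11,121)$\\
2&$\omega_1$&16&$(15,65),\ (16,96)$\\
3&$\omega_7$&21&$(20,80),\ (21,121)$\\
4&$\omega_2,\ 2\omega_8$&24&$(23,49),\ (24,96)$\\
5&$\omega_1+\omega_8$&27&$(27,89)$\\
6&$\omega_6$&30&$(30,100)$\\
7&$\omega_3,\ \omega_7+\omega_8$&32&$(32,64)$\\
8&$\omega_2+\omega_8,\ 2\omega_1$&35&$(35,105)$\\
9&$\omega_1+\omega_7,\ 3\omega_8$&37&$(37,89)$\\
10&$\omega_5,\ \omega_1+2\omega_8$&39&$(39,81)$\\
\bottomrule
\end{tabular}
\end{table}

\medskip
\noindent\textbf{Ninth powers.}
The bounds in Table \ref{table:powers} suffice for Lemma \ref{lem:121} and for the last column of Table \ref{table:main}.

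\begin{table}[htbp]
\centering
\caption{Lower bounds for ninth powers}\label{table:powers}
\renewcommand{\arraystretch}{1.1}
\begin{tabular}{cl@{\qquad}cl@{\qquad}cl}
\toprule
$x$&$x^9>$&$x$&$x^9>$&$x$&$x^9>$\\
\midrule
$71/121$&$0.00824$&$58/80$&$0.0553$&$65/100$&$0.0207$\\
$70/121$&$0.00725$&$65/81$&$0.137$&$60/100$&$0.0100$\\
$69/121$&$0.00637$&$71/89$&$0.130$&$3/4$&$0.0750$\\
$65/49$&$12$&$71/96$&$0.066$&$26/35$&$0.06888$\\
$58/64$&$0.41$&$69/96$&$0.0511$&$65/105$&$0.01335$\\
$49/65$&$0.0786$&$70/100$&$0.0403$&$53/105$&$0.002127$\\
\bottomrule
\end{tabular}
\end{table}

\end{document}
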